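\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage{times}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\JJ}{\mathbf{P}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bC}{\overline{\mathcal{C}}{}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\ch}{\mathrm{ch}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{proposition}[lemma]{Proposition}

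\title[Hilbert schemes and positive braids]{The Hilbert scheme of the curves bounded by a positive braid\\
and the HOMFLY homology of its closure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A knot which is the closure of a positive braid bounds many complex curves in the bidisc, but is rarely the link of a singularity. We form the relative Hilbert scheme of points over the space of all curves whose boundary has a given diagram, and prove that its cohomology is the part of lowest $a$-degree in the HOMFLY homology of the knot. In particular the first formula of Oblomkov and Shende has a counterpart for every positive braid knot, hyperbolic knots included. The main step identifies the relative compactified Jacobian, up to homotopy, with the braid variety.
\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be the germ of a complex plane curve with one branch, $\mu$ its Milnor number, and $K$ its link. Write $C_0^{[l]}$ for the Hilbert scheme of length $l$ subschemes supported at the singular point. Write $\JJ(K)$ for the HOMFLY polynomial, equal to $1$ on the unknot and to $a^2q^{-2}+a^2q^2-a^4$ on the positive trefoil. The first conjecture of Oblomkov and Shende \cite{OS}, now a theorem of Maulik \cite{Mau}, says in this case
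\begin{equation}\label{eq:OS}
\sum_l q^{2l}\chi(C_0^{[l]})=\frac{1}{1-q^2}\left[(q/a)^\mu\,\JJ(K)\right]_{a=0}
\end{equation}
Every knot has a HOMFLY polynomial, and the polynomial has a homological refinement \cite{KR}. The left hand side, however, exists only for certain iterated torus knots. We will supply a left hand side for all positive braid knots, and show that it computes the homology. Such a knot has no preferred complex curve to bound, so we use all the curves at once.

Let $n\ge2$, and let $\Delta$ be the positive half twist on $n$ strands. Fix a braid $\gamma$ whose closure $K$ is a knot, and assume that $\gamma\Delta$ is a positive braid. This holds for all positive $\gamma$, and also for the braids attached to open Richardson varieties in \cite{GL}. Put $\mu=2g=\mathrm{writhe}(\gamma)-n+1$, which we suppose nonnegative. Choose a positive word $\beta'$ for $\gamma\Delta$ and append a reduced word for $\Delta$. The result is a word
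\[\beta=\sigma_{p_1}\cdots\sigma_{p_k}\]
for $\gamma\Delta^2$. Let $D$ be the closed unit disc, and $\oO$ the ring of smooth functions on $D$ which are holomorphic inside, with the $C^\infty$ topology.

\begin{definition}\label{def:M}
Let $f\in\oO[y]$ be monic of degree $n$. For $x=e^{\ii\theta}$, consider the $n$ numbers $\eta=\ii xy$ with $f(x,y)=0$. We say $f\in M$ if their real parts are distinct except at $k$ angles $0<\theta_1<\cdots<\theta_k<2\pi$, and at $\theta_j$:
\begin{itemize}
\item only the $p_j$-th and $(p_j+1)$-st smallest real parts meet, and they cross transversally;
\item the one of these two which was larger before the crossing has the larger imaginary part.
\end{itemize}
We write $\cC^{[l]}\subset M\times(\CC^2)^{[l]}$ for the space of pairs $(f,Z)$, where $Z$ is a length $l$ subscheme of the curve $\{f=0,\ |x|<1\}$.
\end{definition}

Thus the numbers $\eta$ draw the diagram $\beta$. Multiplication by $\ii x$ adds a full twist, so each curve of $M$ is bounded by the closed braid $\gamma$. No condition is placed on the singularities.

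Let $\mathcal{P}(K)$ be the Poincar\'e polynomial of the reduced HOMFLY homology, graded as in \cite{ORS}. The trefoil has $a^2q^{-2}+a^2q^2t^2+a^4t^3$, and $t=-1$ gives $\JJ(K)$. Cohomology is singular, with rational coefficients.

\begin{theorem}\label{thm:main}
The spaces $\cC^{[l]}$ have finite dimensional cohomology, and
\[\sum_{l,i}q^{2l}t^i\dim \mathrm{H}^i(\cC^{[l]})=\frac{1}{1-q^2}\left[(q/a)^\mu\,\mathcal{P}(K)\right]_{a=0}\]
In particular, Equation (\ref{eq:OS}) holds for $K$ with $\cC^{[l]}$ in place of $C_0^{[l]}$.
\end{theorem}

We deduce this from a geometric statement. The word $\beta$ determines a smooth affine variety $X$ of dimension $2g$, the braid variety, recalled in Section \ref{sec:braid}. Let $W$ be the weight filtration on its cohomology.

\begin{theorem}\label{thm:geom}
For $l\ge2g$, the space $\cC^{[l]}$ is weakly homotopy equivalent to $X$. For every $l$,
\[\mathrm{H}^*(\cC^{[l]})\cong W_{2l}\mathrm{H}^*(X)\]
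\end{theorem}

Any braid becomes positive after enough full twists. As a formal consequence, these Hilbert schemes determine the whole HOMFLY polynomial of an arbitrary knot.

\begin{corollary}\label{cor:all}
Given $n$ and $e$, there are finitely many pure positive braids $\nu$ and coefficients $c_\nu\in\QQ(q)[a]$ with the following property. If $\gamma$ is any braid on $n$ strands closing to a knot $K$, and $\gamma\Delta^{2e}$ is positive, then
\[(q/a)^\mu\,\JJ(K)=\sum_\nu c_\nu\sum_l q^{2l}\chi\big(\cC^{[l]}_{\gamma\Delta^{2e}\nu}\big)\]
where the subscript indicates the braid used in Definition \ref{def:M}.
\end{corollary}

\noindent{\bf Aside.} The passage from $X$ to the knot is known. Shende, Treumann, and Zaslow \cite{STZ} counted its points, and Galashin and Lam \cite{GL} and Trinh \cite{Tr} related its weight filtration to HOMFLY homology. For links of singularities, \cite{STZ} proposes to explain Equation (\ref{eq:OS}) by nonabelian Hodge theory with an irregular singular point, together with a $P=W$ statement. The homological conjecture of \cite{ORS} concerns the same links. It is phrased with weight polynomials, and Su \cite{Su} has disproved it; Theorem \ref{thm:main} uses Betti numbers. A general positive braid is not the Stokes diagram of any irregular singular point, so there is no Hitchin system to appeal to. Theorem \ref{thm:geom} says that $M$ can serve as the Hitchin base.

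Complex curves bounded by closed braids go back to Rudolph \cite{Ru}. Casals and Nho \cite{CNh} extend spectral networks to all positive braids by replacing spectral curves with Lagrangian surfaces. The idea of reading a spectral curve from the exponential growth of flat sections we take from Katzarkov, Noll, Pandit, and Simpson \cite{KNPS}.

\vspace{2mm}
After some examples and a review of $X$, the proof runs as follows.
\begin{itemize}
\item A sheaf on a curve of $M$ is a matrix $A(x)$. For large $N$, the equation $\Psi'=NA\Psi$ has Stokes data along the unit circle. This gives a map to $X$, constructed in Section \ref{sec:stokes}.
\item A point of $X$ gives a Hermitian metric on the circle. In Section \ref{sec:dirichlet} we extend it to a flat metric on the disc, and control the boundary of the resulting spectral curve.
\item A sharp peak in the metric forces a crossing to be positive. In Section \ref{sec:equiv} we use peaks to show that the two constructions are inverse up to homotopy.
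\item Section \ref{sec:hilb} passes from matrices to Hilbert schemes and compactified Jacobians. Section \ref{sec:weights} compares the perverse and weight filtrations by proving two opposite inequalities.
\end{itemize}

\noindent{\bf Remark.} We do not treat links with several components, nor the higher $a$-degrees of the homology. The second formula of \cite{OS}, which weights ideals by their number of generators, cannot hold verbatim here. For $\sigma_1^3\sigma_2^3$ it would need an ideal with three generators, hence a triple point on a curve of arithmetic genus two. When $K$ is the link of a singularity, Theorem \ref{thm:main} and Maulik's theorem give $\chi(\cC^{[l]})=\chi(C_0^{[l]})$, but we compare these spaces directly only for two strands.

\section{Two strands, and a pretzel knot}

We begin with one knot of each kind, algebraic and hyperbolic.

\begin{example}
Let $\gamma=\sigma_1^{2g+1}$. After completing the square, $f=y^2-c(x)$. Definition \ref{def:M} confines the boundary phase of $c$ to a contractible set, and leaves the $2g+1$ zeros of $c$ free. The phase and the zeros determine $c$ up to a positive factor. Scaling the zeros and $Z$ towards the origin shows that $\cC^{[l]}$ has the homotopy type of the punctual Hilbert scheme of $y^2=x^{2g+1}$. Both sides of Theorem \ref{thm:main} are
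\[\frac{1+q^4t^2+\cdots+q^{4g}t^{2g}}{1-q^2}\]
\end{example}

\begin{example}
The braid $\sigma_1\sigma_2^2\sigma_1^2\sigma_2^7$ closes to the $(-2,3,7)$ pretzel knot, which is hyperbolic. Here $\mu=10$, and the skein relation gives
\[\left[(q/a)^{10}\JJ\right]_{a=0}=1+q^4+q^6+q^8+q^{10}+q^{12}+q^{14}+q^{16}+q^{20}\]
So the spaces $\cC^{[l]}$ have Euler characteristics $1,1,2,3,4,5,6,7,8,8,9,9,9,\ldots$
\end{example}

\section{The braid variety}\label{sec:braid}

Let $T_p(z)$ and $s_p$ be the $n\times n$ matrices which differ from the identity by the blocks $\left(\begin{smallmatrix}1&z\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ in rows and columns $p,p+1$. Put $B_p(z)=T_p(z)s_p$, and
\[E_j(z)=B_{p_1}(z_1)\cdots B_{p_j}(z_j),\qquad X=\{z\in\CC^k\,|\,E_k(z)=1\}\]
Since $K$ is a knot, the permutation $\pi$ of $\beta$ is an $n$-cycle. Hence, for diagonal matrices,
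\begin{equation}\label{eq:cycle}
t\mapsto t^{-1}\pi(t)\ \text{ is an isomorphism from the torus of $\PGL_n$ to that of $\mathrm{SL}_n$.}
\end{equation}
The product of the $B_p$ along $\Delta$ parameterizes $U\dot w_0$, where $U$ is the upper unipotent group and $\dot w_0$ lifts the longest permutation. So $X$ is the locus where the product along $\beta'$ lies in $\dot w_0^{-1}U$. Replacing $U$ by the Borel subgroup gives the variety studied in \cite{CGGS}, which is empty or smooth of dimension $|\beta'|-\binom n2$. By (\ref{eq:cycle}), its torus action identifies it with $X\times(\CC^*)^{n-1}$. Thus $X$ is smooth of dimension $2g$, and is the quotient by $\PGL_n$ of the variety of closed chains of flags of type $\beta$.

Trinh identifies the weight graded equivariant homology of this variety of chains with the highest $a$-degree of the homology of $\beta$. By Serre duality this is the lowest $a$-degree for $\beta\Delta^{-2}$. In our gradings:

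\begin{theorem}\label{thm:trinh}
(Trinh \cite[Cor. 4]{Tr}; Gorsky--Hogancamp--Mellit--Nakagane \cite{GHMN}.)
\[\left[(q/a)^\mu\,\mathcal{P}(K)\right]_{a=0}=\sum_{i,j}q^{2j}t^i\dim\Gr^W_{2j}\mathrm{H}^i(X)\]
\end{theorem}

So Theorem \ref{thm:geom} implies Theorem \ref{thm:main}. We also need the curious Lefschetz theorem, and since the particular class matters we repeat Mellit's argument. For matrix valued functions write $(F|G)=\mathrm{tr}(F^{-1}dF\wedge dG\,G^{-1})$ and $(F_1|\cdots|F_r)=\sum_j(F_1\cdots F_{j-1}|F_j)$. Replacing adjacent entries $F|G$ by $FG$ subtracts $(F|G)$. On $X$ set
\[\omega=(B_{p_1}(z_1)|\cdots|B_{p_k}(z_k))\]
This form is closed, as will also be seen in Lemma \ref{lem:chern}.

\begin{proposition}\label{prop:mellit}
(Mellit \cite{Me}.) The weights of $\mathrm{H}^*(X)$ are even, and $\omega^m$ induces isomorphisms $\Gr^W_{2g-2m}\mathrm{H}^i(X,\CC)\to\Gr^W_{2g+2m}\mathrm{H}^{i+2m}(X,\CC)$.
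\end{proposition}
\begin{proof}
We stratify, one letter at a time, so as to have $E_j=v_jn_ju_j$ with factors lower unipotent, monomial, and upper unipotent. With $p=p_j$, write $u_{j-1}B_p(z_j)=B_p(t_j)u'$, where $t_j$ is a translate of $z_j$ and $u'\in U$. If $n_{j-1}$ conjugates $T_p$ to lower triangular matrices, then $t_j\in\CC$ is free and $n_j=n_{j-1}s_p$. Otherwise there are two cases. If $t_j=0$, then $n_j=n_{j-1}s_p$. If $t_j\neq0$, we call $j$ a stay; the Gauss decomposition of $B_p(t_j)$ gives $n_j=n_{j-1}h_j$, where $h_j$ has the block $\mathrm{diag}(t_j,t_j^{-1})$.

At a stay let $\alpha_j\in\ZZ^n$ be the image of the $p$-th simple root under $n_{j-1}$. The equation of $X$ is that $n_j=\dot w_0^{-1}$ at the end of $\beta'$. Then there are no stays in $\Delta$, and the ordered product of the reflections in the $\alpha_j$ is the $n$-cycle $\pi$. So the $\alpha_j$ span the root lattice, and the equation fixes $\prod t_j^{\alpha_j}$. A stratum with $b$ free letters in $\beta'$ is therefore $\CC^b\times(\CC^*)^{2g-2b}$.

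Each rewriting above leaves the bracket unchanged, except for the merging of $n_{j-1}$ with $h_j$. Since $v_k=n_k=u_k=1$, on a stratum we have
\[\omega=\sum_{\text{stays }j}(n_{j-1}|h_j)=\sum_{\text{stays }j'<j}\langle\alpha_{j'},\alpha_j\rangle\,d\log t_{j'}\wedge d\log t_j\]
Renumber the stays consecutively. Let $(\lambda_j)$, with $\sum\lambda_j\alpha_j=0$, be in the kernel of this form on the torus, and put $r_j=\sum_{j'\le j}\lambda_{j'}\alpha_{j'}$. Then there is a vector $r$ with $\langle\alpha_j,r_{j-1}+r_j-2r\rangle=0$ for all $j$. That is, $r_j-r$ is the reflection of $r_{j-1}-r$ in $\alpha_j$. So $r$ is fixed by an $n$-cycle, hence by every reflection, and all $r_j$ vanish.

Thus $\omega$ is nondegenerate on each torus, and the assertion holds for the compactly supported cohomology of each stratum. The five lemma and Poincar\'e duality give it for $X$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:all}]
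By Ocneanu's formula \cite{J}, $(q/a)^\mu\JJ$ is a combination of the irreducible characters of the Hecke algebra, with coefficients in $\QQ(q)[a]$ which do not vanish at $a=0$. So its value on $\gamma$ equals its value at $a=0$ on $\gamma\Delta^{2e}c$, for a central element $c$ independent of $\gamma$. Any central element is a polynomial in the Jucys--Murphy braids $\sigma_m\cdots\sigma_1\sigma_1\cdots\sigma_m$, which are pure and positive. Apply Theorem \ref{thm:main} to each term.
\end{proof}

\section{Stokes data on a circle}\label{sec:stokes}

Given angles as in Definition \ref{def:M}, put $x_j=e^{\ii\theta_j}$, and let $I_j$, for $j\in\ZZ/k$, be the arc from $\theta_j$ to $\theta_{j+1}$. A {\em profile} is a smooth real function $u$ on the connected $n$-fold cover of the circle, such that the $n$ values of $\partial_\theta u$ cross as the real parts do in Definition \ref{def:M}. Over $I_j$ we order the branches by increasing derivative, and collect them in a diagonal matrix $u^j$. The same symbol denotes its smooth continuation a little beyond $I_j$. With $p=p_j$, the function
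\[c_j(\theta)=u^{j-1}_{p+1}(\theta)-u^{j-1}_p(\theta)\]
has a nondegenerate local maximum at $\theta_j$. We say that $(z,u,N)$, where $z\in X$, has {\em depth} $\delta$ if
\[|z_j|\le e^{N(c_j(\theta_j)-\delta)}\quad\text{for all }j\]
If a constant matrix $S$ is attached to $I_j$, we call $e^{Nu^j(\theta)}Se^{-Nu^j(\theta)}$ the matrix $S$ {\em seen at} $\theta$. Along $I_j$ its upper entries decay and its lower entries grow.

For $f\in M$, the form $y\,dx=\eta\,d\theta$ has a primitive $w$ on the boundary knot, because the sum of the roots is holomorphic on $D$. Then $u=\re w$ is a profile, defined up to a constant, and
\begin{equation}\label{eq:eta}
\eta=\partial_\theta u+\ii\,\partial_ru
\end{equation}
where $\partial_r$ is the outward normal derivative. The crossing condition reads $\partial_rc_j(x_j)>0$.

Let $\cN$ be the space of $n\times n$ matrices over $\oO$ with characteristic polynomial in $M$. For $A\in\cN$ choose matrices $V^j(\theta)$ of eigenvectors over $I_j$, such that $(V^j)^{-1}\partial_\theta V^j$ has zero diagonal and $V^j=V^{j-1}s_{p_j}$ at $\theta_j$. After a circuit these rules multiply $V^0$ by a diagonal matrix of determinant one. By (\ref{eq:cycle}), exactly one choice closes up, apart from a scalar. Let $\cN_0$ be the locus where we may, and do, take $V^0(0)=1$. Conjugation gives $\cN=\PGL_n\times\cN_0$.

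\begin{lemma}\label{lem:normal}
Let $u$ vary in a compact set of profiles, let $N$ be large and $\epsilon$ small. Suppose that $Y_1\cdots Y_k=1$, and that each $m_j=e^{Nu^{j-1}(\theta_j)}Y_je^{-Nu^j(\theta_j)}$ is within $\epsilon$ of $s_{p_j}$. Then there are $z\in X$ and matrices $S_j$, $j\in\ZZ/k$, continuous in $(Y,u,N)$, such that
\[S_{j-1}^{-1}Y_jS_j=B_{p_j}(z_j)\]
and $S_j$ seen anywhere on $I_j$ is $1+O(\epsilon)$. If already $Y_j=B_{p_j}(z'_j)$, then $z=z'$.
\end{lemma}
\begin{proof}
First seek $S_j$ with unit diagonal and with entry $(p_j,p_j+1)$ zero. As unknowns take its strictly upper part $U_j$ seen at $\theta_j$, and its strictly lower part $L_j$ seen at $\theta_{j+1}$. Seen at the opposite ends, these entries are multiplied by numbers $\tau$ which tend to zero as $N\to\infty$. We solve
\[m_jS_j=S_{j-1}\,d_j\,T_{p_j}(\zeta_j)\,s_{p_j}\]
where both $S$ are seen at $\theta_j$, and $d_j$ is diagonal. For $m_j=s_{p_j}$ there is the trivial solution. At $\tau=0$ the linearization there is invertible, because $s_{p_j}U_js_{p_j}^{-1}$, $L_{j-1}$, $d_j$ and $\zeta_j$ occupy complementary matrix entries. The implicit function theorem gives a unique nearby solution, differing from the trivial one by $O(\epsilon)$. Since $\prod\det d_j=1$, by (\ref{eq:cycle}) we can remove the $d_j$ by multiplying the $S_j$ on the right by diagonal matrices $1+O(\epsilon)$. These are unique up to a common scalar. The last assertion follows from uniqueness.
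\end{proof}

\begin{lemma}\label{lem:wkb}
For $A$ in a compact subset of $\cN_0$ and $N$ large, there are $z=\Phi_N(A)\in X$ and an invertible solution of $\Psi'=NA\Psi$ on $D$, continuous in $(A,N)$, with
\begin{equation}\label{eq:wkb}
\Psi E_j(z)e^{-Nw^j}=V^j\,(1+O(N^{-1/2}))\quad\text{on }I_j
\end{equation}
Suppose the $A$ form a compact family on a larger disc. Then there is $\delta>0$, independent of $N$, such that $(z,u,N)$ has depth $\delta$. Moreover $(\Psi E_{j-1}e^{-Nw^{j-1}})^{\pm1}$ are uniformly bounded on a neighborhood of $x_j$ in $D$ of fixed size.
\end{lemma}
\begin{proof}
We use the classical integral equations \cite{Wa}. Put $R=(V^j)^{-1}\partial_\theta V^j$. Then $\Psi_j=V^jQe^{Nw^j}$ is a solution along $I_j$ when
\[\partial_\theta Q_{ab}=N(\eta_a-\eta_b)Q_{ab}-(RQ)_{ab}\]
Integrate from the left end if $a\le b$ and from the right end if $a>b$, with initial values those of the identity matrix. For $a\ne b$ the kernel is bounded by $e^{-cN(\theta-\theta')^2}$, by transversality, so has integral $O(N^{-1/2})$. The diagonal of $RQ$ involves only off-diagonal entries of $Q$. So we have a contraction, and $Q=1+O(N^{-1/2})$. Extend $\Psi_j$ to a solution on $D$, apply Lemma \ref{lem:normal} to $Y_j=\Psi_{j-1}^{-1}\Psi_j$, and put $\Psi=\Psi_0S_0$. This gives (\ref{eq:wkb}).

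For the rest, fix $j$, let $p=p_j$, and continue $V^{j-1}$ and $w^{j-1}$ holomorphically near $x_j$. Take a small thin rhombus centered at $x_j$, with long diagonal in a direction $\xi$ for which the $\re(y_a\xi)$ are distinct. Integrating the same equations along segments from the two acute vertices gives a solution $V^{j-1}(1+o(1))e^{Nw^{j-1}}$ on the rhombus. Write it as
\[\Psi E_{j-1}F^-=\Psi E_{j-1}T_p(z_j)F^+\]
and view $F^\pm$ by means of $u^{j-1}$. By (\ref{eq:wkb}), $F^-$ is seen as $1+o(1)$ on a fixed arc to the left of $\theta_j$, and $F^+$ on a fixed arc to the right. As $c_j$ has a strict maximum, both entries $F^\pm_{p,p+1}$ are exponentially small when seen at $\theta_j$. The relation $F^-_{p,p+1}=F^+_{p,p+1}+z_jF^+_{p+1,p+1}$ now gives the depth.

It follows that $F^-$ is seen as bounded on both sides of $\theta_j$. So every off-diagonal entry, except $(p+1,p)$, is exponentially small at $\theta_j$, and remains bounded on a small disc about $x_j$. The remaining entry is weighted by $e^{Nc_j}$. It too stays bounded, since $\partial_rc_j>0$ makes $x_j$ a local maximum of $c_j$ on $D$. As $\det F^-\to1$, the last assertion follows.
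\end{proof}

How large $N$ must be for (\ref{eq:wkb}) is locally bounded on the metrizable space $\cN_0$. Taking for $N$ a large continuous function of $A$, we obtain a map
\[\Phi:\cN_0\to X\]
On a compact set it is homotopic to $\Phi_N$ for all large $N$.

\section{The Dirichlet problem}\label{sec:dirichlet}

We now go in the other direction. Let $h$ be a smooth loop of positive definite Hermitian matrices. There is a unique $\Psi_h\in\GL_n(\oO)$ with $\Psi_h^*\Psi_h=h$ on the circle and $\Psi_h(0)$ positive definite, and it depends continuously on $h$ \cite[Thm. 8.1.1]{PS}. Given $N$, put
\[A_h=N^{-1}\Psi_h'\Psi_h^{-1},\qquad A_h^r(x)=rA_h(rx)\]
Call a set of pairs $(h,N)$ {\em tame} if for each $r<1$ close enough to $1$, those $A_h^r$ with $N$ sufficiently large lie in a compact subset of $\cN$.

Fix $\rho>0$, small compared with the arcs $I_j$. Let $(z,u,N)$ satisfy $|z_j|\le e^{Nc_j(\theta)}$ for $|\theta-\theta_j|\le2\rho$. Let $h_j$ be the metric for which the columns of $E_j(z)e^{-Nu^j}$ are orthonormal. Near $\theta_j$, consecutive frames differ by the bounded matrix $B_{p_j}(z_je^{-Nc_j})$. We patch $h_{j-1}$ to $h_j$ on $|\theta-\theta_j|\le\rho$ using a fixed cutoff function, and call the result $h=h(z,u,N)$. It satisfies
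\begin{equation}\label{eq:metric}
\begin{gathered}
C^{-1}h_j\le h\le Ch_j\quad\text{within $2\rho$ of $I_j$,}\\
-CNh\le\partial_\theta h\le CNh,\qquad e^{-CN}\le h\le e^{CN}
\end{gathered}
\end{equation}
where $C$ depends only on $\beta$, $\rho$, and a $C^1$ bound for $u$.

A {\em chart} with constant $\kappa$ along an arc consists of a neighborhood of the arc in $D$, a constant matrix $E$, and a holomorphic diagonal matrix $w$, smooth up to the arc, such that $\re w$ lists the branches of $u$ on the arc and
\begin{equation}\label{eq:chart}
\big|(\Psi_hEe^{-Nw})^{\pm1}\big|\le Ce^{\kappa N(1-|x|)}
\end{equation}
on the neighborhood. Charts come from the two constants theorem. Suppose a holomorphic matrix is bounded by $Ce^{bN}$ on $\{x\in D:|x-x_0|\le\rho\}$, where $|x_0|=1$, and by $C$ on the part of this set with $|x|=1$. Then
\begin{equation}\label{eq:twoconst}
\text{it is bounded by $Ce^{C_\rho bN(1-|x|)}$ for $|x-x_0|\le\rho/2$.}
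\end{equation}
In particular (\ref{eq:metric}) yields a {\em standard chart} along the $\rho$-neighborhood of $I_j$. Take $E=E_j$, and take $w$ holomorphic on $D$, with $\re w$ on the circle equal to $u^j$ cut off outside the $2\rho$-neighborhood of $I_j$. Its constant $\kappa_0$ depends only on $\rho$, on $\sup|u|$, and on the constant in (\ref{eq:metric}). Higher derivatives of $u$ do not enter.

\begin{proposition}\label{prop:tame}
Consider a set of pairs $(h,N)$, each satisfying (\ref{eq:metric}) for some $(z,u,N)$, with uniform constants and with $u$ in a compact set of profiles. Suppose that around each $x_j$ there is a chart of uniform size and constants, with $w$ in a $C^\infty$-compact set, on which $\re w=u^{j-1}$ along the circle and
\[\partial_r\re(w_{p_j+1}-w_{p_j})(x_j)>2\kappa\]
Then the set is tame. If $r$ is close to $1$ and then $N$ is large, the profile of $A_h^r$ and its angles are uniformly close to those of $u$.
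\end{proposition}
\begin{proof}
The Hermitian part of $\ii xA_h$ on the circle is $(2N)^{-1}(\Psi_h^*)^{-1}(\partial_\theta h)\Psi_h^{-1}$, which is bounded. So the $A_h$ are bounded in the Hardy space $H^2$. Take any sequence with $N\to\infty$. Passing to a subsequence, the profiles and the functions $w$ converge, and $A_h\to A$ locally uniformly inside the disc, with $A\in H^2$. It suffices to show that the characteristic polynomial $f$ of $A$ lies in a compact subset of $M$ independent of the sequence, and has profile $u$. We use the given charts near the $x_j$ and the standard charts elsewhere.

{\em Boundary values.} Let $x_0$ be a point of the circle, not a crossing, at which $A$ has a nontangential limit $A_0$. Let $\eta_a$ be the eigenvalues of $\ii x_0A_0$, and let $\nu_a=\ii x_0w_a'(x_0)$. Fix $\tau>0$ and $\sigma\ge0$. For small $d$, consider the segment from $x'=x_0(1-\tau d)$ to $x''=x'+\ii x_0(1+\ii\sigma)d$. We estimate in two ways the logarithms of the singular values of $\Psi_h(x'')\Psi_h(x')^{-1}$, divided by $Nd$, as $N\to\infty$ and then $d\to0$.

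By (\ref{eq:chart}) they are in the limit within $\kappa(2\tau+\sigma)$ of the numbers $\re((1+\ii\sigma)\nu_a)$, arranged in order. On the other hand $A_h$ approaches $A_0$ uniformly on the segment, so they tend to the numbers $\re((1+\ii\sigma)\eta_a)$. This is Perron's stability of the exponents of a constant system. (Make $A_0$ nearly diagonal to bound each exterior power from above. An invariant cone gives the lower bound wherever the exponents have a gap, and concavity gives it elsewhere.)

Let $\tau\to0$. Taking $\sigma=0$ we find $\re\eta_a=\re\nu_a$. These are distinct, so a small $\sigma>0$ gives $|\im(\eta_a-\nu_a)|\le\kappa$. Thus for almost every boundary point,
\begin{equation}\label{eq:segments}
\eta_a\in\nu_a+\ii[-\kappa,\kappa],\qquad a=1,\ldots,n
\end{equation}
These $n$ segments are disjoint at every point of the circle. At a crossing this follows from the hypothesis and (\ref{eq:eta}).

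{\em Regularity.} The coefficients of $f$ lie in $H^{2/n}$ and have bounded boundary values. By Smirnov's theorem they are bounded. Fix any point $x_0$ of the circle, and disjoint neighborhoods of its $n$ segments. By Hilbert's lemniscate theorem there is a polynomial $G$ with $|G|<1$ on the segments and $|G|>2$ outside these neighborhoods. The function $\max_a|G(\ii xy_a(x))|$ is bounded and subharmonic, with boundary values at most $1$ almost everywhere near $x_0$. So it is less than $2$ near $x_0$, and there the roots stay in the chosen neighborhoods. By (\ref{eq:segments}) there is one in each.

Hence near $x_0$ each $\eta_a$ is a bounded holomorphic function, whose real part has the smooth boundary values $\partial_\theta u_a$. It is therefore smooth up to the boundary. The size of the neighborhood and the bounds on all derivatives are uniform, by compactness of the set of charts. Now (\ref{eq:segments}) holds everywhere, so $f$ has profile $u$, and at each crossing the imaginary parts are in the right order by a uniform margin.
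\end{proof}

\section{The homotopy equivalence}\label{sec:equiv}

In this Section we prove:

\begin{theorem}\label{thm:equiv}
The map $\Phi:\cN_0\to X$ is a weak homotopy equivalence.
\end{theorem}

We need two ways of choosing profiles. The first is where the half twist is used; compare the admissible braids of Casals and Ng \cite{CN}.

\begin{lemma}\label{lem:admissible}
There is a profile $u^*$ with $c_j(\theta_j)>0$ for all $j$.
\end{lemma}
\begin{proof}
Let $\Lambda$ be the cone of vectors with strictly increasing coordinates. The increments of $u^j$ along the arcs $I_j$ may be any elements of $\Lambda$, provided $u$ closes up. So we seek a closed itinerary which alternately adds an element of $\Lambda$ and swaps the coordinates $p_j,p_j+1$, these being in increasing order before the swap.

Start at $0$. Before each letter of $\beta'$, and before the first letter of $\Delta$, add enough to land in $\Lambda$. Within $\Delta$ add only tiny vectors. Each pair is swapped there exactly once, so the swaps are allowed, and we finish at some $\lambda\in-\Lambda$. Now start at $\lambda$ instead, and add $-\lambda$ to the first increment.
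\end{proof}

A {\em peak} is a smooth even function $\varphi\ge0$, supported in $[-\rho,\rho]$ and nonincreasing in $|\theta|$. We write $u+\varphi$ for the result of adding $\varphi(\theta-\theta_j)$ to the branch $u^{j-1}_{p_j+1}$, for every $j$.

\begin{lemma}\label{lem:peak}
Let $\cU$ be a compact set of profiles and $\delta>0$. Fix $\rho$ sufficiently small. There are peaks $\varphi$ of arbitrarily small $C^1$ norm such that $u+t\varphi$ is a profile for $u\in\cU$ and $0\le t\le1$, and such that Proposition \ref{prop:tame} applies to the set of all $h(z,u+\varphi,N)$ with $u\in\cU$ and $(z,u,N)$ of depth $\delta$.
\end{lemma}
\begin{proof}
Choose $\rho$ so that $c_j\ge c_j(\theta_j)-\delta$ within $2\rho$ of $\theta_j$. Then the metrics are defined. The derivative of the peak never has sign opposite to that of $c_j$, so $u+t\varphi$ is a profile when $\varphi$ is $C^1$-small. The constant $\kappa_0$ of the standard charts is independent of such $\varphi$. In those charts, up to a term bounded independently of $\varphi$, the normal derivative in Proposition \ref{prop:tame} equals that of the harmonic extension of the peak, namely
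\begin{equation}\label{eq:poisson}
\frac1{4\pi}\int_{-\pi}^{\pi}\frac{\varphi(0)-\varphi(\theta)}{\sin^2(\theta/2)}\,d\theta
\end{equation}
This diverges for a tent function, however small its slope. A close smoothing of a small tent therefore does what is required.
\end{proof}

Since $X$ has the homotopy type of a finite complex, Theorem \ref{thm:equiv} follows from the next two lemmas. In their proofs, families in $\cN$ are tacitly projected to $\cN_0$.

\begin{lemma}
Let $A$ be a family in $\cN_0$ parameterized by a sphere. If $\Phi(A)$ is null-homotopic, so is $A$.
\end{lemma}
\begin{proof}
After a small dilation we may assume that $A$ is holomorphic on a larger disc. Let $u$, $z=\Phi_N(A)$, $\Psi$, and $\delta$ be as in Lemma \ref{lem:wkb}, with $\delta$ less than the numbers $c_j(\theta_j)$ of $u^*$. Join $u$ to $u^*$ by first reparameterizing the circle so that the angles agree, and then interpolating linearly. These paths fill a compact set $\cU$, independent of $N$. Choose $\rho$ as in Lemma \ref{lem:peak}, and smaller than the neighborhoods in Lemma \ref{lem:wkb}. Then choose $\varphi$, with $\epsilon=\sup\varphi$ small. We deform the metric $\Psi^*\Psi$ in two stages.

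First interpolate linearly to $h(z,u,N)$, and continue through $h(z,u+t\varphi,N)$ for $0\le t\le1$. By (\ref{eq:wkb}) these metrics $h$ satisfy (\ref{eq:metric}), and differ from $\Psi^*\Psi$ by a factor at most $Ce^{2\epsilon N}$. By the maximum principle, $|(\Psi_h\Psi^{-1})^{\pm1}|\le Ce^{\epsilon N}$ on $D$. Near $x_j$ take $E=E_{j-1}$, and obtain $w$ from $w^{j-1}$ by adding to the entry $p_j+1$ a function in $\oO$ whose real part on the circle is $t\varphi(\theta-\theta_j)$. By the last assertion of Lemma \ref{lem:wkb} and (\ref{eq:twoconst}), this is a chart with $\kappa=2C_\rho\epsilon$. Since (\ref{eq:poisson}) is nonnegative, its normal derivative at the crossing is at least the original $\partial_rc_j(x_j)>0$. So for small $\epsilon$ this stage is tame.

Next keep the peak, and move $u$ along its path to $u^*$. The reparameterization does not change the depth. During the linear part we also raise $N$ to some $N'$, by interpolating the pair $(Nu,N)$ linearly to $(N'u^*,N')$. The condition of depth $\delta$ is linear in this pair. Finally contract $z$ to a point of $X$. The contraction has compact image, so for $N'$ large we have depth $\delta$ throughout. By Lemma \ref{lem:peak} this stage lies in a tame set which does not depend on $N$, on $N'$, or on the contraction.

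Now choose $r$ near $1$, then $N$, then the contraction, then $N'$. The matrices $A_h^r$ give a homotopy in $\cN$ from a conjugate of $rA(rx)$ to a constant family.
\end{proof}

\begin{lemma}
Every family $z$ in $X$ parameterized by a finite complex is homotopic to $\Phi(A)$ for some family $A$.
\end{lemma}
\begin{proof}
For $N$ large, $(z,u^*,N)$ has a fixed positive depth. Take $u=u^*+\varphi$ from Lemma \ref{lem:peak}, and put $h=h(z,u,N)$ and $A=A_h^r$. Given $\epsilon>0$, choose $r>1-\epsilon$ and then $N$, so that the profile of $A$ and its angles are within $\epsilon$ of those of $u$. By tameness we may assume that $z'=\Phi_N(A)$ is defined, with this same $N$, and is homotopic to $\Phi(A)$. We will join $z$ to $z'$. Below, $C$ and $c$ are positive constants independent of $\epsilon$, and {\em negligible} means $O(e^{-cN})$.

The solution in Lemma \ref{lem:wkb} is $\Psi_h(rx)S_0$ for a constant matrix $S_0$, determined up to a scalar. Put $S_j=E_j(z)^{-1}S_0E_j(z')$. Comparing (\ref{eq:wkb}) with the standard chart shows that, for a suitable choice of the scalar, $S_j^{\pm1}$ seen on $I_j$ is $O(e^{C\epsilon N})$. So the upper entries of $S_j$ are negligible at the right end of $I_j$, and the lower entries at the left end. In particular its diagonal entries have modulus at least $e^{-C\epsilon N}$.

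Let $p=p_j$, and let $F^-$ and $F^+$ be $S_{j-1}$ and $s_pS_js_p^{-1}$ seen at $\theta_j$ by means of $u^{j-1}$. Then
\[F^-T_p(\zeta')=T_p(\zeta)F^+,\qquad \zeta=z_je^{-Nc_j(\theta_j)},\quad \zeta'=z'_je^{-Nc_j(\theta_j)}\]
Here $\zeta$ and both entries $F^\pm_{p,p+1}$ are negligible. The $(p,p+1)$ entry of the equation shows that $\zeta'$ is negligible, and hence so is $F^--F^+$. Thus all off-diagonal entries of $F^\pm$ are negligible, except perhaps $(p+1,p)$.

Subtract from each branch $u^{j-1}_{p_j+1}$ a bump function equal to a small constant $c'$ near $\theta_j$, where $C\epsilon\ll c'\ll c$. We still have a profile. For it, $\zeta$, $\zeta'$, and all off-diagonal entries of $F^\pm$ are exponentially small, the latter even in proportion to the diagonal entries. The diagonals of $F^-$ and $F^+$ agree to a factor $1+o(1)$. As $\pi$ is an $n$-cycle, all diagonal entries of all the $S_j$ agree to such a factor. After dividing by the first entry of $S_0$, each $S_j$ is seen as $1+o(1)$ at both ends of $I_j$.

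Put $S_j(t)=1+t(S_j-1)$. Lemma \ref{lem:normal}, applied to $Y_j=S_{j-1}(t)^{-1}B_{p_j}(z_j)S_j(t)$, gives a homotopy in $X$ from $z$ to $z'$.
\end{proof}

\section{Hilbert schemes and compactified Jacobians}\label{sec:hilb}

We first reduce to finite dimensions. Let $M_d\subset M$ consist of the polynomials of degree at most $d$ in $x$. It is an open semialgebraic subset of an affine space. Let $\cC_d^{[l]}$ be the part of $\cC^{[l]}$ over it.

\begin{lemma}\label{lem:approx}
The map $\varinjlim_d\cC_d^{[l]}\to\cC^{[l]}$ is a weak homotopy equivalence.
\end{lemma}
\begin{proof}
Given a compact family of pairs $(f,Z)$, divide the coefficients of $f$ with remainder by the characteristic polynomial of $x$ on $\oO_Z$. Move each quotient linearly to its Taylor polynomial of a fixed high degree. This homotopy stays in $M$, keeps $Z$ on the curve, and preserves every $M_d$.
\end{proof}

Near its boundary, a curve of $M$ is a connected unramified cover of degree $n$ of an annulus. We glue to it the outer part of the cover $x=t^n$, matching $t=1$ with the first sheet over $x=1$. Over $M_d$ this produces a holomorphic family $\bC_d$ of compact, integral, locally planar curves. It has a smooth section $\infty$ with trivial normal bundle. By the argument principle the discriminant of $f$ has $k-n(n-1)$ zeros in the disc, so the arithmetic genus is $g$.

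We take $d\ge k$. The product of the Tjurina algebras of a curve is a quotient of $\oO[y]/(f,\mathrm{disc}\,f)$, so is spanned by the $x^ay^b$ with $a\le d$ and $b<n$. Thus the family is {\em locally versal}: its base maps submersively to the versal deformation of the singularities of each fibre.

Let $\cJ_d$ be the relative compactified Jacobian \cite{AK}, and let $\bC_d^{[l]}\to\cJ_d$ be the Abel map $I\mapsto I^\vee(-l\infty)$. The subschemes meeting $\infty$ form a divisor $\bC_d^{[l-1]}\subset\bC_d^{[l]}$. Its class $\xi$ restricts to the class of the same name on $\bC_d^{[l-1]}$. Its complement is homotopy equivalent to $\cC_d^{[l]}$, by a radial isotopy supported away from the zeros of the discriminant.

For $l\ge2g$, the Abel map is the projectivization of the Picard bundle $\cE_l$, of rank $l+1-g$, formed from the universal sheaf trivialized along $\infty$. The divisor is a subbundle of hyperplanes, so $\cC_d^{[l]}\to\cJ_d$ is a homotopy equivalence. The Chern classes of $\cE_l$ are independent of $l$, and $\Theta=-c_1(\cE_l)$ is relatively ample \cite{Es}.

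\begin{proposition}\label{prop:stable}
For $l\ge2g$, the spaces $\cC^{[l]}$ and $\cN_0$ are weakly homotopy equivalent.
\end{proposition}
\begin{proof}
Let $y$ act on $\oO^n$ by $A\in\cN$. A homomorphism from this module to $\oO[y]/f$ is the same as a row vector $v$, obtained by taking the coefficient of $y^{n-1}$. In a suitable basis of the target its matrix $\Pi$ has rows $v,vA,\ldots,vA^{n-1}$. So the pairs $(A,v)$ for which $\det\Pi$ has $l$ zeros, none on the circle, are the points of $\cC^{[l]}$ together with an $\oO$-basis of the ideal. Such bases exist locally in families, by the usual charts on the Quot scheme of the line. Thus the pairs form a principal $\GL_n(\oO)$-bundle.

The quotient by the constant group $\GL_n$ is the space $\cV_l$ of pairs with $A\in\cN_0$ and $v_1(1)=1$. Since $\GL_n(\oO)/\GL_n$ is contractible, $\cV_l\to\cC^{[l]}$ is a weak equivalence. The map $\cV_l\to\cV_{l+n}$ sending $v$ to $xv$ covers $I\mapsto xI$, which commutes with the Abel maps. By Lemma \ref{lem:approx} it is a weak equivalence for $l\ge2g$.

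Define $\cV$ like $\cV_l$, but let $v$ be any smooth function on the circle for which $\det\Pi$ is nowhere zero and has winding number $l$. Multiplication by $x^{-m}$ embeds $\cV_{l+mn}$ in $\cV$. Truncating Fourier series and rescaling shows that the direct limit of these subspaces is weakly equivalent to $\cV$. Finally, the entries of the $vV^j$ form a nowhere zero section of a fixed line bundle on the knot, in a fixed homotopy class, with value $1$ at a base point. Such sections form a contractible space, and $\cV$ is its product with $\cN_0$.
\end{proof}

With Theorem \ref{thm:equiv}, this proves the first assertion of Theorem \ref{thm:geom}. From now on, dropping the subscript $d$ from a cohomology group means passing to the inverse limit. All the groups are finite dimensional for fixed $d$, so the limit is exact. For $\cC^{[l]}$ the notation is consistent, by Lemma \ref{lem:approx}. Using $l=2g$ we identify the rings
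\[H:=\mathrm{H}^*(\cJ)=\mathrm{H}^*(X)\]

\begin{theorem}\label{thm:support}
(Maulik--Yun \cite{MY}; Migliorini--Shende \cite{MS}.) Consider a locally versal, flat, projective algebraic family of pointed integral locally planar curves over a smooth base. Its relative Hilbert schemes and compactified Jacobian are smooth. For each of them, the pushforward of $\QQ$ to the base is $\bigoplus_m\mathrm{IC}(R^m)[-m]$, where $R^m$ is the $m$-th direct image over the locus of smooth curves, and $\mathrm{IC}(R^m)$ is its intermediate extension.
\end{theorem}

\begin{lemma}\label{lem:perverse}
There is an increasing filtration $P_0\subset\cdots\subset P_{2g}=H$ with $P_0=\mathrm{H}^*(M)$, such that $\Theta P_j\subset P_{j+2}$, the maps $\Theta^m:\Gr^P_{g-m}\to\Gr^P_{g+m}$ are isomorphisms, and
\[\mathrm{H}^*(\bC^{[l]})=\bigoplus_{b=0}^l\xi^bP_{l-b}\]
\end{lemma}
\begin{proof}
Embed the curves by a high multiple of $\infty$. Then $\bC_d$ is locally pulled back from an algebraic family as in Theorem \ref{thm:support}. The base of that family is locally the product of a ball with the versal deformation of the singularities. The local systems $R^m$, and hence their intermediate extensions, come from the second factor, to which $M_d$ maps submersively. So over $M_d$ the perverse direct images are again the $\mathrm{IC}(R^m)$, compatibly with restriction in $d$, and the relative hard Lefschetz theorem \cite{BBD} holds for $\Theta$.

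Let $\mathcal{K}$ be the pushforward from $\cJ_d$. Index its perverse truncations so that $\mathrm{IC}(R^j)$ sits in degree $j$. By Deligne's Lefschetz criterion $\mathcal{K}$ splits, so the groups $P_j=\mathrm{H}^*(M_d,\tau_{\le j}\mathcal{K})$ form a filtration with the stated Lefschetz property. For a smooth curve $C$, Macdonald \cite{Mac} gives
\begin{equation}\label{eq:macdonald}
\mathrm{H}^*(C^{[l]})=\bigoplus_{j+b\le l}\xi^b\,\mathrm{H}^j(\mathrm{Jac}\,C)
\end{equation}
The Abel map and the powers of $\xi$ define a morphism from $\bigoplus_b(\tau_{\le l-b}\mathcal{K})[-2b]$ to the pushforward from $\bC_d^{[l]}$. By (\ref{eq:macdonald}) it is an isomorphism over the smooth curves, hence on all perverse cohomology sheaves. Now pass to the limit in $d$.
\end{proof}

Since $X$ is affine of dimension $2g$, we have $H^i=0$ for $i>2g$. As $\Theta^g$ is injective on $P_0$, it follows that
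\begin{equation}\label{eq:acyclic}
\mathrm{H}^i(M)=0\quad\text{for }i>0
\end{equation}

\section{The weight filtration}\label{sec:weights}

It remains to replace $P$ by $W$. We begin by locating the Picard bundle on $X$. The argument for the weights is modeled on Shende's for character varieties \cite{Sh}.

\begin{lemma}\label{lem:chern}
For $i\ge1$, the class $\ch_i(\cE_l)\in\mathrm{H}^{2i}(X)$ lies in the image of a morphism of mixed Hodge structures from $\QQ(-i-1)$. The class $\Theta$ is a nonzero multiple of $[\omega]$.
\end{lemma}
\begin{proof}
We compute on $\cV_l$, with $l=2g$. In $K$-theory, $\cE_l=R\Gamma(\oO_{\bC})+\Gamma(I^\vee/\oO_{\bC})$. The first term comes from $M$, and contributes nothing by (\ref{eq:acyclic}). The second is dual to $\Gamma(\oO_Z)$, because $dx/f_y$ trivializes the dualizing sheaf over the disc. Now $\Gamma(\oO_Z)$ is the cokernel of $\Pi$ on $\oO^n$, so up to sign it is the index of a family of Toeplitz operators.

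For a family of loops in $\GL_n$, let $\mathrm{t}_i$ be the class obtained by pulling back the primitive generator of $\mathrm{H}^{2i+1}(\GL_n)$ and integrating over the circle. It is additive for pointwise products. The index realizes Bott periodicity \cite{At}, so $\ch_i(\cE_l)$ is a nonzero rational multiple of $\mathrm{t}_i(\Pi)$.

Fix polynomial paths in $\mathrm{SL}_n$ from $1$ to each $s_p$, and use them to close the arcs $V^j$ into a loop $V$. The matrix $\Pi V^j$ is the Vandermonde matrix of the roots times the diagonal matrix with entries $vV^j$. These data range over a contractible space: the smooth braids with diagram $\beta$ and fixed angles form a convex set, and the $vV^j$ were treated in Proposition \ref{prop:stable}. Hence $\mathrm{t}_i(\Pi)=-\mathrm{t}_i(V)$.

By (\ref{eq:wkb}), $V$ is close to the loop made of the arcs $\Psi E_je^{-Nw^j}$, joined at $\theta_j$ by $\Psi E_{j-1}T_{p_j}(sz_j)e^{-Nw^{j-1}}$, $0\le s\le1$, and then by right multiplication with the fixed path. Scale $w$ to zero, and contract $\Psi(x)$ to $\Psi(0)$. Apart from the constant factor $\Psi(0)$, we are left with a concatenation of paths $E_{j-1}(z)b_j(z_j,s)$, where $b_j$ is polynomial and runs from $1$ to $B_{p_j}(z_j)$. Here we have replaced each pair of joining paths by their pointwise product. This loop is a morphism of varieties $X\times\Gamma\to\GL_n$, where $\Gamma$ is a cycle of affine lines. We have $\mathrm{H}^1(\Gamma)=\QQ(0)$, and the primitive generator spans $\QQ(-i-1)$ \cite[9.1]{De}. This proves the first assertion.

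For $i=1$ the generator is a multiple of $\Omega(F)=\mathrm{tr}(F^{-1}dF)^3$, and $\Omega(FG)=\Omega(F)+\Omega(G)-3\,d(F|G)$. The form $\Omega(E_{j-1})$ does not involve $ds$, and $\Omega(b_j)=0$ since $b_j$ depends on two variables. Integrating over $s$ leaves $\pm3\sum_j(E_{j-1}|B_{p_j}(z_j))=\pm3\omega$ and an exact form.
\end{proof}

\begin{lemma}\label{lem:inject}
The map $\bigoplus_{b=0}^l\xi^b\,W_{2(l-b)}H\to\mathrm{H}^*(\bC^{[l]})$ is injective.
\end{lemma}
\begin{proof}
Take $m$ large, and put $r=m+1-g$. Then
\[\mathrm{H}^*(\bC^{[m]})=H[\xi]\Big/\sum_{a=0}^r c_a(\cE_m)\,\xi^{r-a}\]
The submanifold $\bC^{[l]}$ has class $\xi^{m-l}$, so a class which restricts to zero on it is killed by $\xi^{m-l}$. It suffices to show that $\xi^{m-l}$ is injective on the stated subspace.

Filter the ring by giving $W_{2j}$ degree at most $j$, and $\xi$ degree $2$. By Lemma \ref{lem:chern}, $\ch_i(\cE_m)$ has degree at most $i+1$, which is less than $2i$ for $i\ge2$. So the associated graded ring is
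\[(\Gr^WH)[\xi]\Big/\sum_{a=0}^r\frac{(-\Theta)^a}{a!}\,\xi^{r-a}\]
and it suffices to prove injectivity there. That question depends only on the $\QQ[\Theta]$-module $\Gr^WH$, graded by $j$, and may be checked on direct summands. By Proposition \ref{prop:mellit} this module is a sum of strings $\QQ[\Theta]/\Theta^{s+1}$ generated in degree $g-s$, with $0\le s\le g$.

Every such string is a summand of $\mathrm{H}^*(\mathrm{Jac}\,C)$ for a smooth curve $C$ of genus $g$. For that curve $c(\cE_m)=e^{-\Theta}$ exactly, and the injectivity is immediate from (\ref{eq:macdonald}) for $C^{[m]}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:geom}]
Lemmas \ref{lem:perverse} and \ref{lem:inject} give, for every $l$,
\begin{equation}\label{eq:squeeze}
\sum_{j\le l}\dim W_{2j}\ \le\ \dim\mathrm{H}^*(\bC^{[l]})\ =\ \sum_{j\le l}\dim P_j
\end{equation}
By the Lefschetz property, the rank of $\Theta^m$ on $\Gr^PH$ is $\dim P_{g-m}+\dim P_{g-m-1}$. So for $l\le g$, the right side of (\ref{eq:squeeze}) is the sum of the ranks of $\Theta^{g-l},\Theta^{g-l+2},\ldots$ on $\Gr^PH$. By Proposition \ref{prop:mellit}, the left side is the sum of their ranks on $\Gr^WH$.

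Passing to an associated graded space can only lower a rank. But multiplication by $\Theta$ is a morphism of mixed Hodge structures, by Lemma \ref{lem:chern}, so its powers have the same ranks on $\Gr^WH$ as on $H$. Hence equality holds in (\ref{eq:squeeze}) for $l\le g$. Therefore $\dim\Gr^P_j=\dim\Gr^W_{2j}$ for $j\le g$, and by the Lefschetz symmetries for all $j$.

So equality holds in (\ref{eq:squeeze}) for all $l$, and the map of Lemma \ref{lem:inject} is an isomorphism. In the Gysin sequence
\[\cdots\to\mathrm{H}^{*-2}(\bC^{[l-1]})\to\mathrm{H}^*(\bC^{[l]})\to\mathrm{H}^*(\cC^{[l]})\to\cdots\]
the first map sends $\xi^b\alpha$ to $\xi^{b+1}\alpha$ for $\alpha\in H$. It is thus injective, and its image is the sum of the terms with $b\ge1$. The cokernel is $W_{2l}H$. This proves Theorem \ref{thm:geom}, and with it Theorem \ref{thm:main}.
\end{proof}

\noindent{\bf Remark.} The proof shows that the dimensions of the $\Gr^P_jH$ are read off from the Jordan type of $\Theta$. For a single compactified Jacobian, Yuan \cite{Y} has proved the stronger statement, conjectured in \cite{MY}, that the perverse and Lefschetz filtrations are opposite.

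\begin{thebibliography}{GHMN}
\bibitem[AK]{AK} A. Altman and S. Kleiman, {\em Compactifying the Picard scheme}, Adv. Math. 35 (1980).
\bibitem[At]{At} M. Atiyah, {\em Bott periodicity and the index of elliptic operators}, Quart. J. Math. 19 (1968).
\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, and P. Deligne, {\em Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem[CGGS]{CGGS} R. Casals, E. Gorsky, M. Gorsky, and J. Simental, {\em Algebraic weaves and braid varieties}, arXiv:2012.06931.
\bibitem[CN]{CN} R. Casals and L. Ng, {\em Braid loops with infinite monodromy on the Legendrian contact DGA}, J. Topol. 15 (2022).
\bibitem[CNh]{CNh} R. Casals and Y. J. Nho, {\em Spectral networks and Betti Lagrangians}, arXiv:2504.08144.
\bibitem[De]{De} P. Deligne, {\em Th\'eorie de Hodge III}, Publ. Math. IH\'ES 44 (1974).
\bibitem[Es]{Es} E. Esteves, {\em Very ampleness for theta on the compactified Jacobian}, Math. Z. 226 (1997).
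\bibitem[GL]{GL} P. Galashin and T. Lam, {\em Positroids, knots, and $q,t$-Catalan numbers}, arXiv:2012.09745.
\bibitem[GHMN]{GHMN} E. Gorsky, M. Hogancamp, A. Mellit, and K. Nakagane, {\em Serre duality for Khovanov--Rozansky homology}, Selecta Math. 25 (2019).
\bibitem[J]{J} V. Jones, {\em Hecke algebra representations of braid groups and link polynomials}, Ann. of Math. 126 (1987).
\bibitem[KNPS]{KNPS} L. Katzarkov, A. Noll, P. Pandit, and C. Simpson, {\em Harmonic maps to buildings and singular perturbation theory}, arXiv:1311.7101.
\bibitem[KR]{KR} M. Khovanov and L. Rozansky, {\em Matrix factorizations and link homology II}, Geom. Topol. 12 (2008).
\bibitem[Mac]{Mac} I. G. Macdonald, {\em Symmetric products of an algebraic curve}, Topology 1 (1962).
\bibitem[Mau]{Mau} D. Maulik, {\em Stable pairs and the HOMFLY polynomial}, Invent. Math. 204 (2016).
\bibitem[MY]{MY} D. Maulik and Z. Yun, {\em Macdonald formula for curves with planar singularities}, J. Reine Angew. Math. 694 (2014).
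\bibitem[Me]{Me} A. Mellit, {\em Cell decompositions of character varieties}, arXiv:1905.10685.
\bibitem[MS]{MS} L. Migliorini and V. Shende, {\em A support theorem for Hilbert schemes of planar curves}, J. Eur. Math. Soc. 15 (2013).
\bibitem[ORS]{ORS} A. Oblomkov, J. Rasmussen, and V. Shende, {\em The Hilbert scheme of a plane curve singularity and the HOMFLY homology of its link}, Geom. Topol. 22 (2018).
\bibitem[OS]{OS} A. Oblomkov and V. Shende, {\em The Hilbert scheme of a plane curve singularity and the HOMFLY polynomial of its link}, Duke Math. J. 161 (2012).
\bibitem[PS]{PS} A. Pressley and G. Segal, {\em Loop groups}, Oxford University Press, 1986.
\bibitem[Ru]{Ru} L. Rudolph, {\em Algebraic functions and closed braids}, Topology 22 (1983).
\bibitem[Sh]{Sh} V. Shende, {\em The weights of the tautological classes of character varieties}, Int. Math. Res. Not. (2017).
\bibitem[STZ]{STZ} V. Shende, D. Treumann, and E. Zaslow, {\em Legendrian knots and constructible sheaves}, Invent. Math. 207 (2017).
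\bibitem[Su]{Su} T. Su, {\em A counterexample to the Oblomkov--Rasmussen--Shende conjecture}, arXiv:2612.49281.
\bibitem[Tr]{Tr} M.-T. Trinh, {\em From the Hecke category to the unipotent locus}, arXiv:2106.07444.
\bibitem[Wa]{Wa} W. Wasow, {\em Asymptotic expansions for ordinary differential equations}, Interscience, 1965.
\bibitem[Y]{Y} Y. Yuan, {\em Lefschetz filtration and perverse filtration on the compactified Jacobian}, arXiv:2603.07193.
\end{thebibliography}

\end{document}
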